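\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[$\Z/2$-harmonic spinors and graphs]
{$\Z/2$-harmonic spinors with \\ prescribed singular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
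Homogeneous $\Z/2$-harmonic spinors on $\R^3$ serve as models
for the vertices of singular sets in gauge theory.
We show that every such model occurs on every closed oriented
$3$-manifold, for a suitable smooth metric, and we determine
up to isotopy the graphs along which a $\Z/2$-harmonic spinor
can branch.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a closed, connected, oriented $3$-manifold with a fixed
spin structure. Given a smooth metric on $Y$, write $S$ for the
spinor bundle and $D$ for the Dirac operator.
A {\em $\Z/2$-harmonic spinor} is a triple $(Z,\I,\psi)$, where
$Z\subset Y$ is closed and nowhere dense, $\I$ is a Euclidean line
bundle over $Y\setminus Z$, and $\psi$ is a section of $S\otimes\I$ with
\begin{equation}
  D\psi=0 \quad\text{and}\quad \nabla\psi\in L^2
\end{equation}
whose norm extends to a H\"older continuous function on $Y$ with
zero set $Z$.

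These objects were introduced by Taubes \cite{Ta}. They describe the
loss of compactness for several equations of gauge theory, among them
the Seiberg-Witten equations with two spinors \cite{HW}.
Doan and Walpuski \cite{DW} proved an existence theorem for twisted
Dirac operators in the case $b_1(Y)>1$, and He and Parker \cite{HP}
constructed many examples by gluing. In the latter, $Z$ is a smooth
link. This is also the setting of the deformation theory of Takahashi
\cite{Tk} and Parker \cite{Pa}.

In general one has to allow for vertices. By a {\em graph} we mean a
compact subset $Z\subset Y$ which is a smooth curve away from finitely
many {\em vertices} and which, in some smooth chart about each vertex,
consists of the origin and finitely many rays. An edge is
{\em branched} if $\I$ has monodromy $-1$ around it.
Haydys, Mazzeo, and Takahashi \cite{HMT} suggest that $Z$ is a graph
for generic metrics, prove an index theorem for this situation,
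and point out the need for examples. This raises the problem of
deciding which graphs occur. We know of no earlier example on a closed
$3$-manifold, with a smooth metric and the untwisted operator $D$,
in which more than two branched edges meet at a vertex.
Our first result solves the problem up to ambient topological isotopy.

\begin{theo}\label{thA}
For a non-empty graph $Z\subset Y$ without isolated points,
the following are equivalent:
\begin{enumerate}
\item
All vertices have even valence, and $[Z]=0$ in $H_1(Y;\Z/2)$.
\item
For some smooth metric on $Y$, there is a $\Z/2$-harmonic spinor whose
zero set is a graph isotopic to $Z$ with all edges branched.
\end{enumerate}
\end{theo}

The local structure at the vertices can be prescribed as well.
A {\em cone} is a non-zero harmonic spinor $\phi$ on the complement of
finitely many rays in Euclidean $\R^3$, twisted by a Euclidean line
bundle, which is homogeneous of some degree $d>0$ and bounded on the
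unit sphere. Its norm extends continuously to $\R^3$ and vanishes
precisely at the origin and along finitely many {\em zero rays},
which include the branched ones (Lemma \ref{conelem}).
Taubes and Wu \cite{TW} found cones with the symmetries of regular
polyhedra, and Chen and He \cite{CH1} found cones with any even number
$2k\ge4$ of branched rays.

\begin{theo}\label{thB}
Let $Z\subset Y$ be a graph and $\I$ be a Euclidean line bundle over
$Y\setminus Z$. For each vertex $v$, let a cone $\phi_v$ and an oriented
chart centered at $v$ be given. Assume that, in this chart, the edges
at $v$ are zero rays of $\phi_v$ and the branched edges are precisely
the branched rays. Then there are a smooth metric $g$ on $Y$ and a
$\Z/2$-harmonic spinor $(Z,\I,\psi)$ such that
\begin{enumerate}
\item
$g$ and $\psi$ agree to infinite order at $v$ with the Euclidean metric
and with $\phi_v$, for each vertex $v$;
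\item
$\psi$ vanishes to order exactly $1/2$ along the open branched edges
and to order exactly $1$ along the other open edges.
\end{enumerate}
\end{theo}

In particular, every cone occurs on every $Y$: take two vertices in a
ball and join them by as many edges as there are branched rays.

The case where $\I$ is trivial is also of interest.
By a theorem of B\"ar \cite{Ba}, the zero set of a non-trivial harmonic
spinor on $Y$ is countably $1$-rectifiable. We obtain a partial converse.

\begin{theo}\label{thC}
Every graph in $Y$ is the zero set of an ordinary harmonic spinor
for some smooth metric on $Y$.
\end{theo}

The closest earlier work is that of Chen and He \cite{CH2} on
$\Z/2$-harmonic $1$-forms. They vary the metric to obtain complicated
singular sets on $\R^3$, examples associated with graphs in a ball, and
non-degenerate examples on all closed oriented $3$-manifolds.
For $1$-forms, the metric enters only through the Hodge star operator,
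so that harmonicity amounts to an algebraic relation between two closed
forms. A nowhere vanishing spinor determines three $2$-forms
$\omega_1,\omega_2,\omega_3$, see \eqref{currents}. It is harmonic if
and only if they are closed and satisfy one further, non-linear
differential equation. Most of our work goes into solving this equation.
Away from $Z$, the outcome is as follows.

\begin{theo}\label{thD}
Let $M$ be a compact, connected spin $3$-manifold with boundary.
Let $g$ be a metric and $\psi$ be a nowhere vanishing harmonic spinor
on a neighborhood of $\partial M$. Then the germ of $(g,\psi)$ along
$\partial M$ extends to a smooth metric and a nowhere vanishing
harmonic spinor on $M$ if and only if
\[
  \int_{\partial M}\omega_a=0 \quad\text{for $a=1,2,3$}.
\]
\end{theo}

We use several known ideas. The relation between spinors and
divergence free frames appears, for example, in \cite{AMM}, and the
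construction of such frames by convex integration is due to Gromov
\cite{Gr}. Our linear solution operators are those of Bogovski\u{\i},
in the form given in \cite{CM}, and the conic ones of Mao and Tao
\cite{MT}. Cancelling finitely many linear obstructions by quadratic
terms is an idea from the gluing theory of the Einstein equations
\cite{CR,MOT}, and placing copies of one local deformation along a fine
net goes back to Lohkamp \cite{Lo}.

In Section \ref{secframe} we rewrite the Dirac equation in terms of
frames and study the Euclidean model. Theorem \ref{thD} is proved in
Section \ref{secext}. In Section \ref{secray} we turn formal solutions
along a ray into exact ones, and in Section \ref{secgraph} we construct
the formal solutions and prove Theorems \ref{thA}--\ref{thC}.
The appendix contains a regularity lemma which is needed twice.
The letter $C$ denotes constants whose value is immaterial.

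\tableofcontents

\section{Spinors and frames}\label{secframe}

\subsection{The Dirac equation for a frame}
Let $M$ be an oriented $3$-manifold with a volume form $\mu$.
We regard a spin structure as a double cover $\tilde P$ of the bundle
of all oriented frames. Twisting by a Euclidean line bundle just
changes $\tilde P$, so that no separate discussion of $S\otimes\I$ is
needed. A {\em pair} $(g,\psi)$ consists of a metric with volume form
$\mu$ and a nowhere vanishing spinor.

Fix a unit vector $\psi_0\in\C^2$. Since $\operatorname{Spin}(3)$ acts
simply transitively on the unit sphere of $\C^2$, there is a unique
orthonormal spin frame in which $\psi$ has components $|\psi|\psi_0$.
Let $(e_a)$ be the underlying frame and $(e^a)$ be its dual, and set
\begin{equation}\label{currents}
  X_a:=|\psi|^2e_a,\qquad \omega_a:=\iota_{X_a}\mu,\qquad
  \tau\mu:=\sum e^a\wedge de^a .
\end{equation}
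We have $|\psi|^6=\mu(X_1,X_2,X_3)$. Hence pairs correspond, via the
frame $(X_a)$, bijectively to sections of $\tilde P$. In particular,
a homotopy of $(X_a)$ through frames lifts to a homotopy of pairs.

\begin{lem}\label{dirac}
With a sign depending only on conventions,
\[
  D\psi=\frac1{2|\psi|^2}\sum(\dv X_a)\,e_a\cdot\psi\pm\frac14\tau\psi .
\]
Thus $D\psi=0$ if and only if the $\omega_a$ are closed and $\tau=0$.
\end{lem}

\begin{proof}
Let $\Gamma_{abc}=\langle\nabla_{e_a}e_b,e_c\rangle$.
On the unit spinor $\psi/|\psi|$, the operator $D$ acts as Clifford
multiplication by $\frac14\sum\Gamma_{abc}e_ae_be_c$.
The terms with $a=b$ or $a=c$ add up to $\frac12\sum(\dv e_a)e_a$.
Since $de^b=\sum\Gamma_{abc}e^a\wedge e^c$, the others add up to
$-\frac14\tau e_1e_2e_3=\pm\frac14\tau$. The product rule gives the
formula. Finally, $\psi$ and the $e_a\cdot\psi$ are linearly
independent over $\R$.
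\end{proof}

\subsection{Deformations}
Let $(g,\psi)$ be a pair and $u=(u_{ab})$ be a function with values in
real $3\times3$ matrices of norm less than $1$. Denote by
$(g^u,\psi^u)$ the pair with frame
\[
  X_a^u:=X_a+\sum u_{ab}X_b
\]
obtained by lifting the linear homotopy. Define an endomorphism of $TM$
by $\hat ue_a=\sum u_{ab}e_b$, and let $\delta=\det(1+u)$. Then
\begin{equation}\label{deform}
  \delta^{-1/3}(1+\hat u):(TM,g)\to(TM,g^u)
\end{equation}
is an isometry, and $\psi^u=\delta^{1/6}\psi$ under the induced
identification of spinor bundles. Let $(\theta^a)$ be the coframe dual
to $((1+\hat u)e_a)$, and define a function $\Phi(u)$ by
\[
  \Phi(u)\mu:=\sum\theta^a\wedge d\theta^a .
\]
Multiplying a coframe by a function $f$ multiplies this $3$-form by
$f^2$. Therefore $\psi^u$ is harmonic if and only if
\begin{equation}\label{system}
  \dv X_a^u=0\quad(a=1,2,3)\qquad\text{and}\qquad\Phi(u)=0 .
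\end{equation}

Write $\partial u=(e_c(u_{ab}))$ and $\mathbf c=(de^a(e_b,e_c))$.
Since $\theta^a=\sum((1+u)^{-1})_{ba}e^b$, there are universal smooth
functions $\fa$ and $\fb$ such that
\begin{equation}\label{phi}
  \Phi(u)=\fa(u)\cdot\partial u+\fb(u)\cdot\mathbf c,\qquad
  \fa(0)\cdot\partial u=-\sum\epsilon_{abc}\,e_c(u_{ab}) .
\end{equation}

\subsection{The Euclidean model}
For the standard frame of $\R^3$, let $L_0u$ and $Q_0(u)$ be the linear
and the quadratic part of $\Phi(u)$. We call a matrix field
{\em solenoidal} if its rows are divergence free.
For a matrix field $B$, set $\check B:=B-\frac12(\tr B)I$.
With $\curl$ applied to each row, $\curl\check B$ is solenoidal,
and \eqref{phi} gives
\begin{equation}\label{divdiv}
  L_0\curl\check B
  =\sum\partial_j\partial_k\check B_{jk}-\Delta\tr\check B
  =\sum\partial_j\partial_kB_{jk} ,
\end{equation}
where $\Delta=\sum\partial_j^2$. The obstruction to writing a function
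$f$ as such a double divergence, with compact support, is the vector
of moments
\[
  \mathbf m(f):=\Big(\int f\,dy,\int yf\,dy\Big)\in\R^4 .
\]
It can be compensated by $Q_0$. Let $U_R\subset\R^3$ be the open ball
of radius $R$ about the origin.

\begin{lem}\label{bumps}
There are smooth solenoidal fields $v_0,\dots,v_4$ with disjoint compact
supports in $U_{1/3}$ and with $L_0v_\alpha=0$ such that
$q_\alpha:=Q_0(v_\alpha)$ and $q:=q_0+\dots+q_4$ satisfy:
\begin{enumerate}
\item $\mathbf m(q_1),\dots,\mathbf m(q_4)$ is a basis of $\R^4$;
\item $\mathbf m(q)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v$ is symmetric, then $\theta^a=dy^a+\sum s_{ab}dy^b$ with a
symmetric matrix $s=-v+O(v^2)$, and
$\sum dy^a\wedge ds_{ab}\wedge dy^b=0$. Hence $L_0v=0$ and
$Q_0(v)=\sum\langle v^a,\curl v^a\rangle$, where the $v^a$ are the
rows of $v$.

Let $P=(0,-\partial_3,\partial_2)$ and $P'=(\partial_3,0,-\partial_1)$.
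For $f,h\in C_c^\infty(\R^3)$, the field
$v_{ab}=P_aP_bf+P'_aP'_bh$ is symmetric and solenoidal. We have
$P\cdot(\nabla\times P)=P'\cdot(\nabla\times P')=0$,
$P\cdot P'=-\partial_1\partial_2$, and
$P\cdot(\nabla\times P')=-\partial_3\Delta$.
Integration by parts gives
\[
  \int Q_0(v)=2\int f\,\partial_1\partial_2\partial_3\Delta h .
\]
Thus there are such fields $v^\pm$ with $\int Q_0(v^\pm)=\pm1$.
After translations, $\mathbf m(Q_0(v^\pm))=(\pm1,0)$.
The substitution $v\mapsto\lambda v(\lambda\,\cdot)$ preserves this
property, so that the supports may be taken arbitrarily close to the
origin. Let $p_1,\dots,p_4\in U_{1/3}$ be the vertices of a regular
tetrahedron centered at the origin, and set $v_0=2v^-$ and
$v_\alpha=v^+(\,\cdot-p_\alpha)$ for $\alpha\ge1$.
\end{proof}

Define linear functionals $\ell_\alpha$ by $\ell_0=0$ and
$\mathbf m(f)=\sum\ell_\alpha(f)\mathbf m(q_\alpha)$.
Call a compact set $A\supset U_{1/3}$ {\em star-shaped} if it contains
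all segments from points of $A$ to points of $U_{1/3}$.

\begin{lem}\label{right}
There is a pseudo-differential operator $R$ of order $-1$, from
compactly supported functions to solenoidal fields, with
\[
  L_0Rf=f-\sum\ell_\alpha(f)q_\alpha .
\]
If $f$ is supported in a star-shaped set, then so is $Rf$, in the same set.
\end{lem}

\begin{proof}
Choose $\vartheta\in C_c^\infty(U_{1/3})$ with integral $1$.
By \cite[Section 3]{CM}, the associated Bogovski\u{\i} operator
$\mathcal B$ is pseudo-differential of class $S^{-1}_{1,0}$, satisfies
$\dv\mathcal Bf=f-\vartheta\int f$, and preserves the property of being
supported in a given star-shaped set.
Let $f_0=f-\sum\ell_\alpha(f)q_\alpha$. Since $\mathbf m(f_0)=0$, we have
$\dv\mathcal Bf_0=f_0$ and $\int(\mathcal Bf_0)_j=-\int y_jf_0=0$.
Hence $B_{jk}:=(\mathcal B(\mathcal Bf_0)_j)_k$ satisfies
$\sum\partial_j\partial_kB_{jk}=f_0$. Set $Rf:=\curl\check B$ and
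use \eqref{divdiv}.
\end{proof}

For $f$ with all $|\ell_\alpha(f)|<1$, we define
\begin{equation}\label{V12}
  V_1(f):=\sum\sqrt{1+\ell_\alpha(f)}\;v_\alpha,\qquad
  V_2(f):=R(f-q) .
\end{equation}
The two lemmas give
\begin{equation}\label{model}
  L_0V_1(f)=0,\qquad L_0V_2(f)+Q_0(V_1(f))=f .
\end{equation}

\section{Extension from the boundary}\label{secext}

\subsection{The scalar equation}
We first assume that the linear equations in \eqref{system} hold already.

\begin{prop}\label{scalar}
Let $(g,\psi)$ be a pair with closed forms $\omega_a$. Suppose that
$\tau$ is supported in a compact domain $W$ with smooth boundary,
contained in the interior of $M$. Then there is a smooth $u$,
supported in $W$, such that $\psi^u$ is harmonic.
\end{prop}

\begin{proof}
Let $s>0$ be small and $\rho=s^3$. All constants below are independent
of $s$. Choose a maximal $\rho$-separated set $\{x_i\}$ among the
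points of $W$ at distance at least $\rho$ from $\partial W$, and let
\[
  \kappa_i:U_4\to M,\qquad
  \kappa_i(y)=\exp_{x_i}\Big(\rho\sum y_ae_a(x_i)\Big) .
\]
The sets $\kappa_i(U_{1/3})$ are disjoint, and the sets $\kappa_i(U_2)$
cover $W$. Each $\kappa_i(U_4)$ meets a bounded number of the others,
and the transition maps have bounded derivatives of every order.
Choose $\chi_i\in C_c^\infty(\kappa_i(U_3))$ with $\sum\chi_i=1$ near $W$
such that the derivatives of $\chi_i\circ\kappa_i$ are bounded.

The sets $\kappa_i^{-1}(W)\cap\bar U_3$ are star-shaped for small $s$.
Only charts which meet $\partial W$ need consideration. In such a chart,
let $h$ be the signed distance to $\partial W$, positive in $W$ and
divided by $\rho$. Then $|\nabla^2h|\le C\rho$ and $h\ge2/3$ on
$U_{1/3}$. If $h(y)\ge0$, $p\in U_{1/3}$, and $0\le\lambda\le1$, then
$h(y+\lambda(p-y))\ge\frac23\lambda-C\rho\lambda\ge0$.

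For a matrix field $v$ supported in $\bar U_3$, define a matrix field
$J_iv$ on $M$, supported in $\kappa_i(\bar U_3)$, by
\[
  \kappa_i^*\sum_b(J_iv)_{ab}\,\omega_b
  =\rho^2|\psi(x_i)|^2\sum_bv_{ab}*dy^b .
\]
If $v$ is solenoidal, then these forms are closed. Moreover,
$(J_iv)\circ\kappa_i$ is the product of $v$ with a matrix function which
is $I+O(\rho)$ in every $C^k$-norm.

Let $H^k_W$ be the space of $H^k$-functions on $M$ supported in $W$,
with the norm $\max_i\|w\circ\kappa_i\|_{H^k(U_4)}$.
For $w\in H^2_W$, put $f_i=(\chi_iw)\circ\kappa_i$ and
\[
  u_j(w):=\sum_iJ_iV_j(f_i),\qquad u(w):=su_1(w)+s^2u_2(w) .
\]
By Lemma \ref{right}, $u_1$ and $u_2$ are maps from a closed ball of
fixed radius about $0\in H^2_W$ to $H^3_W$, bounded together with their
first derivatives. The vector fields $X_a^{u(w)}$ are divergence free,
and $\Phi(u(w))$ is supported in $W$.

Set $Lu=\rho\,\fa(0)\cdot\partial u$ and
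$Q(u)=\rho\,(\fa'(0)u)\cdot\partial u$. Since $H^2(U_4)$ is an algebra,
\eqref{phi} yields
\[
  \rho\,\Phi(u(w))=sLu_1+s^2\big(Lu_2+Q(u_1)\big)+O(s^3)+O(\rho) .
\]
Here and below, the bounds hold in $H^2_W$ for the remainders and for
their derivatives with respect to $w$. In the chart $\kappa_i$, the
operators $LJ_i$ and $Q\circ J_i$ differ from $L_0$ and $Q_0$ by
$O(\rho)$. The summands of $u_1$ have disjoint supports.
Hence \eqref{model} gives
\[
  Lu_1=O(\rho),\qquad Lu_2+Q(u_1)=\sum\chi_iw+O(\rho)=w+O(\rho) .
\]
It follows that $w\mapsto w-s^{-2}\rho\,\Phi(u(w))$ and its derivative
are $O(s)$. For small $s$, this map is a contraction of our ball,
and its fixed point $w$ satisfies $\Phi(u(w))=0$.

It remains to prove that $u=u(w)$ is smooth. Up to a smooth summand,
$u$ is equal to
\[
  Pw:=s^2\sum J_iR\big((\chi_iw)\circ\kappa_i\big),
\]
and $P$ is a pseudo-differential operator of order $-1$. Since $L_0R$ is
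the identity modulo smoothing operators and $|u|=O(s)$, the principal
symbol of $s^{-2}\rho\,\fa(u(x))\cdot\partial P$ at a point $x\in W$ is
$\sum\chi_i(x)+O(s)=1+O(s)$. Thus Lemma \ref{regular} applies.
\end{proof}

\subsection{Divergence free frames}
A first order differential relation for sections of a vector bundle is
{\em ample} if the following holds. Whenever the value of a section at
a point and its derivatives along a hyperplane are fixed, each path
component of the set of allowed transverse derivatives has the whole
fiber as its convex hull. Gromov's theorem says that, for an open and
ample relation, a formal solution which is holonomic near a closed set
is homotopic, through formal solutions which are fixed near that set,
to a holonomic one; see \cite[Section 2.4]{Gr} or
\cite[Theorem 18.4.1]{EM}.

\begin{proof}[Proof of Theorem \ref{thD}]
The condition is necessary, by Lemma \ref{dirac} and Stokes' theorem.
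Assume that it holds. Extend the germ of $g$ to $M$, and let $\mu$ be
the volume form. The spinor bundle has real rank $4$, so that the germ
of $\psi$ extends without zeros. Since $H^3(M,\partial M;\R)=\R$, our
assumption provides closed $2$-forms $\gamma_a$ on $M$ which agree with
$\omega_a$ near $\partial M$.

Consider the open relation, for triples of $1$-forms $\alpha_a$, that
the vector fields $X'_a$ with $\iota_{X'_a}\mu=\gamma_a+d\alpha_a$ form
an oriented frame. If the derivatives of the $\alpha_a$ along a
hyperplane $\ker\xi$ are fixed, then the vector $c=(\xi(X'_a))\in\R^3$
is fixed, while the components of the $X'_a$ in $\ker\xi$ are arbitrary.
For $c=0$, the relation cannot be satisfied. For $c\ne0$, the allowed
set is the preimage of $\operatorname{GL}^+(2,\R)$ under an affine map
onto the space of $2\times2$ matrices. This set is connected, and its
convex hull is the whole space. Hence the relation is ample.

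The forms $\omega_a-\gamma_a$, taken as formal values of $d\alpha_a$,
define a formal solution which vanishes near $\partial M$. By Gromov's
theorem, $(X_a)$ is homotopic, relative to a neighborhood of
$\partial M$, to a divergence free frame. Lift the homotopy and apply
Proposition \ref{scalar} to the resulting pair.
\end{proof}

\section{Correction along a ray}\label{secray}

\subsection{Tame spinors}
Write points of Euclidean $\R^3$ as $(z,t)\in\C\times\R$ with
$z=re^{i\theta}$. For $0<\eps<1/4$ and $0<r_0\le\eps/8$, let
\[
  \Omega:=\{0<r<2\eps t,\ r<r_0,\ t<5\},
\]
endowed with either of its two spin structures.

\begin{dfn}
A smooth tensor or spinor field $f$ on $\Omega$ is {\em negligible} if
$|\nabla^jf|\le C_{j,N}r^N$ for all $j$ and $N$. A spinor $\psi$ on
$\Omega$ is {\em tame} if, for some $n$ and all $j$,
\[
  C^{-1}r^n\le|\psi|\le C\quad\text{and}\quad
  |\nabla^j\psi|\le C_jr^{-j}|\psi| .
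\]
\end{dfn}

\begin{prop}\label{correct}
Let $\psi$ be tame. Assume that $D\psi$ is negligible and vanishes
outside $\{r\le\eps t,\ t\le2\}$. Then, after decreasing $r_0$, there
is a negligible $u$ on $\Omega$ which vanishes outside
$\{r\le\eps t,\ t\le3\}$ such that $\psi^u$ is harmonic with respect
to $g^u$.
\end{prop}

The proof uses a right inverse of the double divergence which moves
supports away from the axis.

\subsection{A solution operator}
Choose a finite partition of unity $\chi_i(\theta)$ on the circle with
$\supp\chi_i\subset\{|\theta-\theta_i|\le\pi/6\}$. Let $k_i$ be a smooth
function on $S^2$ with integral $1$, supported in the set of directions
of vectors $p=(p_z,p_t)$ with
\[
  \eps p_t/2\le|p_z|\le\eps p_t,\qquad |\arg p_z-\theta_i|\le\pi/6 .
\]
Define an operator from functions to symmetric matrix fields by
\begin{equation}\label{G}
  Gw(x):=\sum_i\int k_i\Big(\frac p{|p|}\Big)\frac{p\otimes p}{|p|^3}\,
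  (\chi_iw)(x-p)\,dp .
\end{equation}
Integration along rays shows that the double divergence of each kernel
is the Dirac measure at the origin. Hence
$\sum\partial_j\partial_k(Gw)_{jk}=w$.

If $y=x-p$ contributes to \eqref{G}, then
\begin{equation}\label{causal}
  r(y)+\eps|p|/8\le r(x)\le r(y)+\eps p_t .
\end{equation}
Therefore $G$ preserves the property of being supported in
\[
  K:=\{r\le\eps t,\ t\le2+8r/\eps\} .
\]
Furthermore, if $|w|\le r^N$ with $N\ge1$, then, for $j=0,1$,
\begin{equation}\label{gain}
  |\nabla^jGw|
  \le C\int_0^{8r/\eps}\lambda^{1-j}(r-\eps\lambda/8)^N\,d\lambda
  \le\frac CN\,r^{N+2-j},
\end{equation}
where $C$ does not depend on $N$.

For $x$ off the axis, let $w_x(y)=w(x+r(x)y)$, $y\in U_{1/4}$.
Denote by $\HH^k_N$ the Banach space of functions or matrix fields $w$
on $\{r>0\}$, supported in $K$, with finite norm
\[
  \|w\|_{k,N}:=\sup_x\,r(x)^{-N}
  \big(\|w_x\|_{L^\infty}+\|w_x\|_{H^k}\big) .
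\]
For all $k\ge0$ and $N\ge1$, the operator
\begin{equation}\label{Gmap}
  G:\HH^k_N\to\HH^{k+2}_{N+2}
\end{equation}
is bounded. To see this, rescale so that $r(x)=1$. The kernels in
\eqref{G} are homogeneous of degree $-1$ and smooth away from the origin.
Their parts near $p=0$ define pseudo-differential operators of order
$-2$. The remaining parts are smooth and, by \eqref{causal}, are
integrated over a bounded region on which $r$ is bounded.

\begin{proof}[Proof of Proposition \ref{correct}]
Fix a smooth function $\zeta:\R\to[0,1]$ which is $1$ on
$(-\infty,1/4]$ and $0$ on $[1/2,\infty)$, and let
$\zeta_\rho=\zeta(r/\rho)$. Any ball $x+r(x)U_{1/4}$ which meets
$K\cap\{r\le r_0/2\}$ lies in $\Omega$. By tameness, the $j$-th
derivatives of $e_a$, $r\mathbf c$, and $r\nabla\log|\psi|$ are
$O(r^{-j})$. By Lemma \ref{dirac}, $\dv X_a$ and $\tau$ are negligible
and supported in $K$. Set
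\[
  u^0_{ab}:=-|\psi|^{-2}\langle\dv G(\zeta_{r_0}\dv X_a),e_b\rangle,
  \quad
  (\mathcal CB)_{ab}:=|\psi|^{-2}\langle\curl(\check BX_a),e_b\rangle .
\]
Then $u^0$ is negligible, by \eqref{Gmap}, and the fields $X_a^u$ are
divergence free on $\{r<r_0/4\}$ for any $u$ of the form
\[
  u=u^0+\mathcal CGw .
\]

Let $L$ be the linearization of $\Phi$ at $0$. By \eqref{divdiv} and the
rotational invariance of the double divergence,
\[
  L\mathcal CB=\sum\partial_j\partial_kB_{jk}
  +r^{-1}b_1\cdot\nabla B+r^{-2}b_0\cdot B
\]
for symmetric $B$, where the $j$-th derivatives of $b_0$ and $b_1$ are
$O(r^{-j})$. Hence $T:=\zeta_{r_0}(L\mathcal CG-1)$ is bounded from
$\HH^k_N$ to $\HH^{k+1}_N$, and its norm on $\HH^0_N$, equipped with
the equivalent norm $\sup r^{-N}|w|$, is at most $C/N$; see
\eqref{gain} and \eqref{Gmap}. Thus there is $N_0$ such that $1+T$ is
invertible on $\HH^0_N$ for all $N\ge N_0$. Since $T$ gains a derivative,
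$1+T$ is then invertible on $\HH^2_N$ as well.

For small $\rho>0$, we solve
\begin{equation}\label{fix}
  (1+T)w+\zeta_\rho\,\mathcal N(w)=0,\qquad
  \mathcal N(w):=\Phi(u^0+\mathcal CGw)-L\mathcal CGw ,
\end{equation}
in the closed unit ball of $\HH^2_{N_0}$. On the rescaled balls,
$r(x)\Phi$ is a smooth map from a neighborhood of $0$ in $H^3$ to $H^2$,
with uniform bounds. For $w$ in the unit ball, $u_x$ has $H^3$-norm
$O(r(x))$. Therefore, for $w,w'$ in the unit ball and any $N\ge N_0$,
\begin{equation}\label{quad}
  \|\zeta_\rho(\mathcal N(w)-\mathcal N(w'))\|_{2,N+1}
  \le C_N\|w-w'\|_{2,N},
\end{equation}
where $C_N$ does not depend on $\rho$. Replacing $N+1$ by $N$ on the
left gains a factor $\rho$. Moreover, $\mathcal N(0)=\Phi(u^0)$ is
negligible and supported in $K$. For small $\rho$, the contraction
principle gives a solution $w$ of \eqref{fix}, and then $\Phi(u)=0$ on
$\{r<\rho/4\}$.

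If $w\in\HH^2_N$, then $(1+T)w\in\HH^2_{N+1}$, by \eqref{fix} and
\eqref{quad}, and hence $w\in\HH^2_{N+1}$. Thus $w$ belongs to
$\HH^2_N$ for all $N$. Now apply Lemma \ref{regular} to $r(x)w_x$ and
$u_x$ on the rescaled balls in $\{r<\rho/4\}$ which meet $K$.
The coefficients, the rescaled operators $\mathcal CG$, and the smooth
remainders form bounded families, and the relevant principal symbol is
$1+O(|u|)=1+O(\rho)$. Hence the functions $r(x)w_x$ are bounded in every
$C^k(U_{1/8})$. Their $H^2$-norms are $O(r(x)^N)$ for all $N$, and by
interpolation so are all their $C^k$-norms. Hence $w$ and $u$ are
negligible after decreasing $r_0$. They are supported in $K$, where
$t\le3$.
\end{proof}

\section{Cones and graphs}\label{secgraph}

\subsection{Formal solutions}
In the coordinates $(z,t)$, a spinor with components $(\psi_1,\psi_2)$
is harmonic if and only if
\begin{equation}\label{euclid}
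  \partial_t\psi_1+2\partial_z\psi_2=0,\qquad
  2\partial_{\bar z}\psi_1-\partial_t\psi_2=0 .
\end{equation}
Let $\sigma=1/2$ if the monodromy around the axis is $-1$, and
$\sigma=0$ otherwise. Put $\Lambda=\{\sigma,\sigma+1,\dots\}$.
We consider formal series $\sum_{\lambda\in\Lambda}r^\lambda
f_\lambda(\theta,t)$ with smooth coefficients and this monodromy.
For $\lambda\in\Lambda$ and a smooth $\C^2$-valued function $\beta$
of $t$, set
\begin{equation}\label{E}
  E_\lambda[\beta]:=
  \begin{pmatrix}
  z^\lambda F_\lambda\beta_1
    +\frac{\bar z^{\lambda+1}}{2\lambda+2}F_{\lambda+1}\beta_2'\\[3pt]
  \bar z^\lambda F_\lambda\beta_2
    -\frac{z^{\lambda+1}}{2\lambda+2}F_{\lambda+1}\beta_1'
  \end{pmatrix},
\end{equation}
where
\[
  F_\lambda:=\sum_{k\ge0}
  \frac{(-r^2\partial_t^2/4)^k}{k!\,(\lambda+1)\cdots(\lambda+k)} .
\]
Comparison of coefficients shows that $E_\lambda[\beta]$ solves
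\eqref{euclid} formally. Conversely, the lowest term of a formal solution
has holomorphic first and anti-holomorphic second component, so that it
is of the form $(\beta_1z^\lambda,\beta_2\bar z^\lambda)$. By induction,
the formal solutions are precisely the sums
$\sum_{\lambda\in\Lambda}E_\lambda[\beta_\lambda]$.
For constant $\beta$, we obtain the exact solutions which are
independent of $t$ and homogeneous of degree $\lambda$.

\begin{lem}\label{conelem}
Let $\phi$ be a cone of degree $d$. Along the positive $t$-axis,
$r^{-\sigma}\phi$ is smooth in $(r,\theta,t)$ up to $r=0$. There are
$m\in\Lambda$ and $c\in\C^2\setminus\{0\}$ such that, for small $r/t$,
\begin{align*}
  |\phi-t^{d-m}(c_1z^m,c_2\bar z^m)|&\le Ct^{d-m-1}r^{m+1},\\
  |\nabla^j\phi|&\le C_jt^{d-m}r^{m-j} .
\end{align*}
In particular, $\phi$ has only finitely many zero rays.
\end{lem}

\begin{proof}
The components of $\phi$ are harmonic functions. If $\sigma=0$, they
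extend analytically across the ray since they are locally bounded.
If $\sigma=1/2$, they restrict to bounded two-valued eigenfunctions $f$
on $S^2$. In the stereographic coordinate $w=z/(1+t)$, we have
$\Delta f=V(|w|^2)f$ with $V$ analytic. Separation of variables gives
\[
  f=\sum_{\lambda\in\frac12+\Z}
  a_\lambda e^{i\lambda\theta}|w|^{|\lambda|}h_\lambda(|w|^2),
\]
where $h_\lambda(0)=1$ and the Taylor coefficients of $h=h_\lambda$
satisfy $4k(k+|\lambda|)h_k=(Vh)_{k-1}$. Hence the $h_\lambda$ have a
common convergent majorant, and $|h_\lambda-1|\le1/2$ on a fixed disc.
Thus $|a_\lambda|\le C^{|\lambda|+1}$, and the series for $|w|^{-1/2}f$
converges near $w=0$ with all derivatives in polar coordinates.

In both cases, the expansion of $\phi$ at $r=0$ is not zero, since
$\phi\ne0$. It is a formal solution, and the assertions follow from
the form of its lowest term and homogeneity.
\end{proof}

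We now change a cone along one of its zero rays so that it becomes
independent of $t$ for $t\ge2$. At the same time, we may lower the order
of vanishing.

\begin{lem}\label{standard}
In the situation of Lemma \ref{conelem}, let $\nu\in\Lambda$ with
$\nu\le m$, and let $\beta\in\C^2\setminus\{0\}$. For small $\eps$ and
then small $r_0$, there is a tame spinor $\psi$ on $\Omega$ with
negligible $D\psi$ such that
\begin{enumerate}
\item
$\psi=\phi$ for $r\ge\eps t$, and $\psi=E_\nu[\beta]$ for $t\ge2$;
\item
$r^{-\nu}(\psi-\phi)$ is smooth in $(r,\theta,t)$ up to $r=0$ and $t=0$,
and vanishes to infinite order at $t=0$;
\item
$r^{-\nu}\psi$ does not vanish at $r=0$ for $t>0$.
\end{enumerate}
If $\sigma=0$, then $\psi$ extends smoothly across the ray.
\end{lem}

\begin{proof}
Let $\sum E_\lambda[\beta_\lambda]$ be the expansion of $\phi$.
Let $\eta(t)=e^{-1/t}$, and let $b\in\C^2$ be a unit vector which is
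orthogonal, over $\R$, to the real plane $\{(c_1w,c_2\bar w):w\in\C\}$.
For $\lambda\ge\nu$, choose smooth functions $\gamma_\lambda$ on $\R$,
vanishing for $t\le0$, as follows. On $(0,1]$, let $\gamma_\nu=\eta b$
if $\nu<m$, and let $\gamma_\lambda=0$ in all other cases.
For $t\ge3/2$, let $\beta_\nu+\gamma_\nu=\beta$ and
$\beta_\lambda+\gamma_\lambda=0$ for $\lambda>\nu$.
Since $\C^2\setminus\{0\}$ is connected, we can arrange that
$\beta_\nu+\gamma_\nu$ has no zeros for $t>0$.

By Borel's lemma, there is a spinor $\xi$ with expansion
$\sum E_\lambda[\gamma_\lambda]$ such that $r^{-\nu}\xi$ is smooth in
$(r,\theta,t)$. We take it to vanish for $t\le0$, and for $t\le1$ if
$\nu=m$. Then $D\xi$ is negligible. Set
\[
  \psi:=\phi+\zeta\Big(\frac r{\eps t}\Big)\xi
  \qquad\text{for $t\le3/2$} .
\]
For $3/2\le t\le2$, the right side differs from $E_\nu[\beta]$ by a
negligible spinor, and we pass to $E_\nu[\beta]$ with a cutoff function
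of $t$. The derivatives of $\zeta(r/\eps t)$ are supported where $r$ is
comparable to $t$, and $\xi$ is negligible there. Hence $D\psi$ is
negligible, and (1)--(3) hold. If $\sigma=0$, the terms of \eqref{E} are
polynomials in $z$ and $\bar z$, which gives the last assertion.

It remains to check tameness. For $t\ge1$, it follows from (3) and
smoothness in polar coordinates. Let $t\le1$. For small $\eps$, the cone
$\phi$ is tame, by Lemma \ref{conelem}. This settles the case $\nu=m$.
It also settles the region $r\ge t^3$, since $\psi-\phi$ is negligible
there. Let finally $\nu<m$ and $r\le t^3$. Then $\zeta(r/\eps t)=1$ for
small $r_0$. By the choice of $b$, the sum of the leading terms of $\xi$
and $\phi$,
\[
  \eta\,(b_1z^\nu,b_2\bar z^\nu)+t^{d-m}(c_1z^m,c_2\bar z^m),
\]
has norm comparable to $\Theta:=\eta r^\nu+t^{d-m}r^m$, which is bounded
below by a power of $r$. We have
$|\eta^{(j)}|\le C_jt^{-2j}\eta\le C_jr^{-2j/3}\eta$, and the $j$-th term
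of $E_\nu[\eta b]$ is $\eta^{(j)}r^{\nu+j}$ times a function of $\theta$.
Expanding $\xi$ to sufficiently high order, we conclude that the
remaining part of $\psi$ is $O(r^{1/3}\Theta)$ and that
$|\nabla^j\psi|\le C_jr^{-j}\Theta$. Hence $\psi$ is tame for small $r_0$.
\end{proof}

\subsection{Prescribed cones}

\begin{proof}[Proof of Theorem \ref{thB}]
By adding vertices of valence two, with the cone $(z^{1/2},0)$ or
$(z,0)$, we may assume that each edge joins two different vertices.
Extend the Euclidean metrics of the charts, by means of tubular
neighborhoods of the edges, to a flat metric near $Z$ for which each
edge is a geodesic of length $8$. For a vertex $v$, let $Z_v$ consist of
$v$ and the initial parts $0<t<5$ of the edges at $v$. A thin
neighborhood $N_v$ of $Z_v$ is isometric to an open subset of $\R^3$,
with the edges lying on zero rays of $\phi_v$. The meridians of the
edges generate $H_1(N_v\setminus Z_v)$. Hence we can identify
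$S\otimes\I$ over $N_v\setminus Z_v$ with the bundle in which $\phi_v$
takes its values.

Assign to each edge the number $\nu=1/2$ if it is branched, and $\nu=1$
otherwise. Along its middle part $3<t<5$, choose a non-zero harmonic
section of $S\otimes\I$ which is invariant under translation along the
edge and homogeneous of degree $\nu$. Seen from either end of the edge,
this section is of the form $E_\nu[\beta]$ with a constant $\beta\ne0$.
To each zero ray of $\phi_v$ which is not an edge, assign $\nu=0$ and
any $\beta\ne0$; such a ray is not branched.

Choose $\eps$ so small that the regions $\Omega$ about the different
zero rays of $\phi_v$ are disjoint. In each of them, apply Lemma
\ref{standard} and then Proposition \ref{correct}. Since $\psi$ is tame,
the endomorphism $\hat u$ is negligible. It is supported in
$\{r\le\eps t\}$, so that its extension by zero is smooth and vanishes
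to infinite order along the ray and at $v$. By \eqref{deform}, and after
shrinking $N_v$, we obtain a smooth metric on $N_v$ and a harmonic
section $\psi$ of $S\otimes\I$ over $N_v\setminus Z_v$. Along the rays
with $\nu=0$, this section is smooth and non-zero, and it is harmonic
there by continuity. Thus it has no zeros in $N_v\setminus Z_v$.
For $t>3$, the metric is the flat one and $\psi$ is the section chosen
above. Hence the data for the different vertices fit together on a
neighborhood of $Z$.

Properties (1) and (2) of the theorem follow from Lemma \ref{standard}.
By Lemma \ref{conelem} and since $d>0$, the norm of a cone is locally
H\"older continuous and its derivative is locally square integrable.
Near $v$, and up to a smooth positive factor, $\psi$ differs from
$\phi_v$ by terms which are either smooth or $r^{1/2}$ times smooth in
polar coordinates. Therefore $\psi$ has the same two properties near $Z$.

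Let $M$ be the complement of a thin open regular neighborhood of $Z$
with smooth boundary. Then $M$ is connected, and $(g,\psi)$ is defined
near $\partial M$. The forms $\omega_a$ are closed and bounded near $Z$.
By Stokes' theorem, $\int_{\partial M}\omega_a$ does not change when the
neighborhood shrinks. Since the area of its boundary can be made
arbitrarily small, these integrals vanish. Theorem \ref{thD} now extends
$(g,\psi)$ over $M$ without zeros.
\end{proof}

\subsection{Prescribed graphs}

\begin{proof}[Proof of Theorem \ref{thC}]
The operator $D$ maps homogeneous polynomial spinors of degree $d$ on
$\R^3$ to those of degree $d-1$. Its kernel therefore has complex
dimension at least $2\binom{d+2}2-2\binom{d+1}2=2d+2$. Vanishing along a
given ray amounts to two linear conditions. Hence any finite set of rays
consists of zero rays of a polynomial cone. Apply Theorem \ref{thB}
with trivial $\I$.
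\end{proof}

\begin{lem}\label{exist}
For each $k\ge1$, there is a cone with exactly $2k$ branched rays.
\end{lem}

\begin{proof}
For $k=1$, take $(z^{1/2},0)$. For $k\ge2$, Theorem 1.2 of \cite{CH1}
provides $2k$ points on $S^2$ and a non-zero eigensection $f$ of the
Laplacian, with values in the line bundle with monodromy $-1$ around
each of the points, such that $|f|$ and $|df|$ extend continuously by
zero to these points. Write the eigenvalue as $(d+1)(d+2)$ with $d>-1$.
Then $F(x)=|x|^{d+1}f(x/|x|)$ is harmonic, and
$\phi=\nabla F\cdot\psi_0$ is a non-zero harmonic spinor which is
homogeneous of degree $d$ and bounded on $S^2$. Its components restrict
to bounded eigensections with eigenvalue $d(d+1)$. The expansion in the
proof of Lemma \ref{conelem} justifies integration by parts, and the
line bundle has no parallel section. Hence $d(d+1)>0$, that is, $d>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
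With coefficients in $\Z/2$, duality gives an exact sequence
\[
  H^1(Y\setminus Z)\to H_1(Z)\to H_1(Y),
\]
in which the first map sends a line bundle to the sum of its branched
edges. Thus (1) holds if and only if there is a line bundle $\I$ for
which all edges are branched. In particular, (2) implies (1).

Assume (1). For a vertex $v$ of valence $2k$, choose a cone $\phi_v$ as
in Lemma \ref{exist} and an oriented chart in which $Z$ consists of
rays. Let $h_s$, $0\le s\le1$, be a smooth isotopy of $S^2$, starting at
the identity, such that $h_1$ maps the directions of these rays to those
of the branched rays of $\phi_v$. For small $\rho$, the map
\[
  x\mapsto|x|\,h_{\zeta(|x|/\rho)}(x/|x|)
\]
extends to a homeomorphism of $Y$ which is isotopic to the identity and
a diffeomorphism away from $v$. After applying these maps at all
vertices, $Z$ and $\I$ satisfy the assumptions of Theorem \ref{thB}.
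\end{proof}

\appendix
\section{A regularity lemma}

All pseudo-differential operators are of type $(1,0)$. Functions may
be vector valued, except for $w$.

\begin{lem}\label{regular}
Let $U\subset\R^3$ be open and $P$ be a properly supported
pseudo-differential operator of order $-1$ on $U$. Let
$w\in H^2_{\rm loc}$, and let $u=Pw+f$, with $f$ smooth, solve a scalar
equation
\[
  a(x,u)\cdot\nabla u+b(x,u)=0
\]
with smooth $a$ and $b$. Assume that, for each $x_0\in\supp w$, the
operator $a(x_0,u(x_0))\cdot\nabla P$ of order $0$ is elliptic at $x_0$.
Then $w$ is smooth.

If $P$, $f$, $a$, $b$, and $w\in H^2_{\rm loc}$ range over bounded
families and the ellipticity is uniform, then $w$ ranges over a bounded
subset of $C^\infty(U)$.
\end{lem}

\begin{proof}
Suppose that $w\in H^k_{\rm loc}$ with $k\ge2$. Then $u$,
$\alpha:=a(\cdot,u)$, and $b(\cdot,u)$ belong to
$H^{k+1}_{\rm loc}\subset C^1$. With $A=\nabla P$, we get
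$\alpha\cdot Aw\in H^{k+1}_{\rm loc}$.

Let $x_0\in\supp w$, and let $E$ be a parametrix of $\alpha(x_0)\cdot A$
near $x_0$. Choose cutoff functions $\chi$ and $\chi'$ supported close to
$x_0$, with $\chi=1$ near $x_0$ and $\chi'=1$ near $\supp\chi$. Put
$v=\chi w$ and $\beta=\chi'(\alpha-\alpha(x_0))$. Since $[A,\chi]$ has
order $-1$ and $(1-\chi')Av$ is smooth,
\[
  v+Tv\in H^{k+1},\qquad T:=E\,\beta\cdot A .
\]
Here we may assume that $E$ and $A$ have compactly supported kernels.
Take the support of $\chi'$ so small that $T$ has norm at most $1/4$
on $L^2$. For $|\gamma|\le k+1$, the commutator $[\partial^\gamma,T]$ is
bounded from $H^k$ to $L^2$, by the Sobolev product estimates, since
$\nabla\beta\in H^k$ and $k\ge2$. By interpolation,
\[
  \|Th\|_{H^{k+1}}\le\tfrac12\|h\|_{H^{k+1}}+C\|h\|_{L^2}
  \quad\text{for all $h\in H^{k+1}$} .
\]
Hence $T$ has norm at most $1/2$ with respect to the norm
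$\|h\|_{H^{k+1}}+4C\|h\|_{L^2}$. Thus $1+T$ is invertible on both $L^2$
and $H^{k+1}$, and so $v\in H^{k+1}$. Induction on $k$ proves the first
assertion. For bounded families, $\alpha$ is bounded in $C^1$, so that
the cutoff functions and all constants can be chosen uniformly.
\end{proof}

\end{document}
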